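# Lagrangian intersections beyond cuplength, and two counterexamples to the exact Arnold conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hirschi and Porcelli bound the number of intersections of a relatively exact Lagrangian with a Hamiltonian image by its cuplength in a generalised cohomology theory, under an orientability hypothesis. We weaken the hypothesis and replace cuplength by an invariant that can exceed all such cuplengths by an arbitrary amount. We then show that an orientability hypothesis is necessary: there are exact Lagrangians of arbitrarily large integral cuplength that meet a Hamiltonian image transversely in four points. Finally, we show that the critical-number form of the Arnold conjecture fails even for the zero section of a cotangent bundle.

## 1. Introduction

Let $L^n\subset (X,\omega)$ be a closed connected Lagrangian. Throughout, $L'$ denotes its image under a compactly supported Hamiltonian diffeomorphism. The standing hypothesis of [HP] is

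> **(H)** $X$ is closed or Liouville, and $\omega\cdot\pi_2(X,L)=0$.

Let $\operatorname{Crit}(L)$ be the least number of critical points of a smooth function on $L$. The Arnold conjecture, as stated in [HP, Conjecture 1.3], asserts that under (H)
$$\#(L\cap L')\ge \operatorname{Crit}(L).\tag{AC}$$
We write $\operatorname{cat}(L)$ for the least number of open sets, each contractible in $L$, that cover $L$. For a ring spectrum $R$, the cuplength $c_R(L)$ is the least $k$ such that all $k$-fold products in $\widetilde R^*(L)$ vanish.

### Previous results

Let $\mathcal D$ be the component of the constant maps in the space of maps $(D^2,S^1)\to(X,L)$. Let $\mathrm{ev}\colon\mathcal D\to L$ be evaluation at a boundary point, and let $\mathrm{Ind}$ be the Cauchy–Riemann index bundle on $\mathcal D$.

- Under (H), Hofer [Ho] and Floer [F2] proved $\#(L\cap L')\ge c_{\mathbb F_2}(L)$. For transverse intersections, Floer [F1] proved the bound $\dim H_*(L;\mathbb F_2)$.
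- Hirschi and Porcelli [HP, Theorem 1.9] proved $\#(L\cap L')\ge c_R(L)$ when $\mathrm{Ind}$ is $R$-orientable.
- Blakey [B] and Blakey–Bonciocat [BB] obtained further bounds from Floer homotopy types, for example through Steenrod squares, under framing hypotheses.
- Rezchikov [Re] obtained transverse bounds in odd characteristic for exact $L$ when $w_2$ vanishes on $\pi_2(L)$.
- For zero sections, generating functions [LS] give the Q-category bound of Moyaux and Vandembroucq [MV]. For the diagonal of a closed manifold with $\omega$ and $c_1$ vanishing on $\pi_2$, (AC) is due to Rudyak and Oprea [Ru, RO].

The recent counterexamples to degenerate Arnold conjectures [O, J, Go, BK, JY] contain spheres of nonzero area, so they do not satisfy (H).

### New results

For a parametrised spectrum $E$ over $L$ [MS], write $E^*(L)$ for the homotopy groups of its spectrum of sections.

**Definition.** The *twisted cuplength* $\tau_R(L)$ is the least $k\geq 1$ with the following property. For all parametrised spectra $E_1,\dots,E_k$ and all classes $a_i\in E_i^*(L)$ that restrict to zero at a point, the product $a_1\cdots a_k$ maps to zero in $(R\wedge E_1\wedge\dots\wedge E_k)^*(L)$.

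Taking $E_i=R$ and multiplying gives $c_R\le\tau_R$. The usual covering argument gives $\tau_R\le\operatorname{cat}$. Taking Eilenberg–MacLane spectra of local systems shows that $\tau_{H\mathbb Z}$ dominates cuplength with arbitrary local coefficients. Likewise $\tau_{H\mathbb F_2}$ dominates cuplength with local systems of $\mathbb F_2$-vector spaces.

Put $\xi=\mathrm{ev}^*TL-\mathrm{Ind}$, and consider the condition

> **(W)** $w_2(L)$ vanishes on $\ker(\pi_2L\to\pi_2X)$.

**Theorem A.** *Assume (H). If $\xi$ is $R$-orientable over every finite complex mapping to $\mathcal D$, then*
$$\#(L\cap L')\ge\tau_R(L).$$
*The hypothesis on $\xi$ always holds for $R=H\mathbb F_2$. For $R=H\mathbb Z$ it is equivalent to (W).*

If $\mathrm{Ind}$ is $R$-orientable, then so is its restriction $TL$ to the constant discs, and hence so is $\xi$. Thus Theorem A contains the theorem of Hirschi and Porcelli.

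**Corollary A′.**
1. *For every $r$ there is a closed manifold $L$ with $c_R(L)\le2$ for every ring spectrum $R$, such that $\#(L\cap L')>r$ for every embedding satisfying (H).*
2. *(AC) holds if (W) holds and $\operatorname{cat}(L)=n+1$.*
3. *(AC) holds whenever $n\le3$.*

When (W) fails, odd torsion can be cancelled by a Hamiltonian isotopy.

**Theorem B.** *Let $L$ be a closed simply connected Lagrangian of dimension $n\ge6$ in any symplectic manifold. If (W) fails, then some $L'$ is transverse to $L$ and satisfies*
$$\#(L\cap L')=\dim H_*(L;\mathbb F_2).$$

Under (H), Floer's bound shows that this is the exact transverse minimum.

**Corollary B′.** *For every $r$ there is a closed simply connected exact Lagrangian $L$ in a Weinstein manifold, with $c_{\mathbb Z}(L)>r$ and $c_{\mathbb F_3}(L)>r$, that meets some $L'$ transversely in exactly four points.*

So the Hirschi–Porcelli inequality is false without an orientability hypothesis, and (AC) fails by an unbounded amount. The next theorem shows that orientability does not rescue (AC).

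**Theorem C.** *There is a closed simply connected $16$-manifold $N$ with the following property. For all large $m$, the zero section $L=N\times S^m\subset T^*L$ meets some $L'$ in exactly four points, while $\operatorname{Crit}(L)\ge5$.*

We do not decide whether $\#(L\cap L')\ge\operatorname{cat}(L)$ always holds for zero sections.

The proof of Theorem A follows the cobordism strategy of [Ho, Ru, HP]. Theorems B and C exploit the fact that the germ of the pair (zero section, graph of $df$) does not remember the signature of the Hessian of $f$. Merging critical points along arcs is due to Takens [T]. An analogue for Hamiltonian fixed points appears in [JY].

## 2. The lower bound

**Proposition 2.1.** *Assume (H) and $\#(L\cap L')=k<\infty$. There are a compact manifold $\mathcal W$ with boundary $L\sqcup P$ and a map $\mathcal W\to\mathcal D$ such that:*

1. *on $L$, the map is the inclusion of the constant discs;*
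2. *$T\mathcal W$ is stably the pullback of $\mathrm{Ind}\oplus\mathbb R$;*
3. *$P$ is covered by $k$ open sets on each of which $\mathrm{ev}$ is null-homotopic.*

*Proof.* Let $H$ be a compactly supported Hamiltonian whose time-one map takes $L$ to $L'$. It has exactly $k$ time-one chords from $L$ to $L$. Fix a compatible almost complex structure $J$, convex at infinity if $X$ is Liouville. Replace $\mathcal D$ by its $W^{3,2}$ version. Identify $D^2\setminus\{\pm1\}$ with $\mathbb R\times[0,1]$, and take $\mathrm{ev}(u)=u(0,0)$.

Let $\beta\colon\mathbb R\to[0,1]$ be compactly supported, equal to $1$ on $[-r,r]$, and monotone on each side. For $(u,\lambda)\in\mathcal D\times[0,1]$ consider
$$\partial_su+J\bigl(\partial_tu-\lambda\beta(s)X_{H_t}(u)\bigr)=0.\tag{1}$$
We use the following standard consequences of (H); see [Ho, Oh, AH].

- Equation (1) defines a Fredholm section with compact zero set.
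- At $\lambda=0$ the solutions are the constant discs, and they are regular.
- The energies and images of the solutions are bounded independently of $r$.
- Solutions of Floer's equation on $[-1,1]\times[0,1]$ with bounded images and energies tending to zero have a subsequence whose central paths converge smoothly to a chord.

Let $\mathcal P$ be the solution set at $\lambda=1$. By (H), the action is well defined on paths from $L$ to $L$ that are homotopic to constant paths. Let $C$ be the set of actions of chords in this class, so $|C|\le k$. For $u\in\mathcal P$, let $a_u(s)$ be the action of $u(s,\cdot)$. On $[-r,r]$ we have $a_u'=-\int|\partial_su|^2dt$.

Let $\Omega\subset L$ be a union of disjoint open balls about the initial points of the chords. There is $\varepsilon>0$, independent of $r$, such that $u(s,0)\in\Omega$ whenever $u$ has energy less than $2\varepsilon$ over $[s-1,s+1]\subset[-r,r]$. For $c\in C$ put
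$$I_c(u)=\{s\in(1-r,r-1): a_u(s-1)<c+\varepsilon,\ a_u(s+1)>c-\varepsilon\}.$$
By monotonicity of $a_u$ this is an open interval, possibly empty. For $s\in I_c(u)$ we have $u(s,0)\in\Omega$.

Every $u\in\mathcal P$ has a window of length two carrying energy $O(1/r)$. So for large $r$, the open sets $U_c=\{u:I_c(u)\ne\emptyset\}$ cover $\mathcal P$. A partition of unity gives a continuous selection $s_c(u)\in I_c(u)$ on $U_c$. Shrink the $U_c$ to a closed cover, and extend the restrictions of the $s_c$ continuously to $\mathcal D$. The open sets
$$U_c'=\{u\in\mathcal D:u(s_c(u),0)\in\Omega\}$$
cover $\mathcal P$. On $U'_c$, the map $\mathrm{ev}$ is homotopic to a map into $\Omega$, so it is null-homotopic.

Finally, add to (1) a finite-dimensional space of perturbations that vanish near $\lambda=0$ and span the cokernels along the zero set. Near the zero set, the enlarged solution space is a finite-dimensional manifold. Its fibre over a small generic perturbation is a compact manifold $\mathcal W$ satisfying 1 and 2. The boundary $P$ at $\lambda=1$ lies in $\bigcup U_c'$, which gives 3. ∎

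**Proof of Theorem A.** We may assume $\#(L\cap L')=k<\infty$. We claim that
$$\mathrm{ev}^*\colon(R\wedge E)^*(L)\to(R\wedge \mathrm{ev}^*E)^*(P)$$
is injective for every parametrised spectrum $E$.

Put $Y=L\times\mathbb R^M$ with $M$ large. Embed $\mathcal W$ neatly in $Y\times[0,1]$, covering $\mathrm{ev}$, with $L$ as the zero section at time $0$ and $P$ at time $1$. The normal bundle is stably $\xi$, so it has a Thom class. This restricts to classes
$$t_0\in R^M(Y,Y\setminus L),\qquad t_1\in R^M(Y,Y\setminus P).$$
For a large ball $B\subset\mathbb R^M$, they have the same image $\bar t\in R^M(Y,Y\setminus (L\times B))$. Since $t_0$ is a Thom class, the map
$$\bar t\cdot{}\colon (R\wedge E)^*(L)\to(R\wedge E)^{*+M}(Y,Y\setminus (L\times B))$$
is an isomorphism: this holds over a point, and then by Mayer–Vietoris. If $\mathrm{ev}^*a=0$, then $t_1\cdot a=0$ by excision to a tubular neighbourhood of $P$. Hence $\bar t\cdot a=0$, so $a=0$. This proves the claim.

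Given $a_1,\dots,a_k$ as in the definition of $\tau_R$, the class $\mathrm{ev}^*a_i$ vanishes on the $i$-th open set of Proposition 2.1. So the product vanishes on $P$, and the claim gives $\tau_R(L)\le k$.

Every virtual bundle is $H\mathbb F_2$-orientable, so it remains to compute $w_1(\xi)$. The group $\pi_1\mathcal D$ is generated by loops of constant discs and by $\pi_3(X,L)$. The bundle $\xi$ is trivial on the constant discs. On a loop of based null-homotopic discs, $w_1(\mathrm{Ind})$ equals $w_2(L)$ evaluated on the torus swept out by the boundaries [Ge, Theorem 1.1]. Thus $w_1(\xi)(\gamma)=w_2(\partial\gamma)$ for $\gamma\in\pi_3(X,L)$. The image of $\partial$ is $\ker(\pi_2L\to\pi_2X)$, so $w_1(\xi)=0$ is equivalent to (W). ∎

For a finite connected complex $Y$, let $M(Y)$ be the double of a smooth regular neighbourhood of $Y$ in $\mathbb R^n$, with $n$ large. It has the fundamental group of $Y$, and $Y$ is a homotopy retract of it. By Poincaré–Lefschetz duality, it is a homology sphere over any ring over which $Y$ is acyclic.

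**Proof of Corollary A′.** (1) Let $Y_0$ be the Poincaré sphere minus an open ball, and put $L=M(Y_0^r)$. This is an integral homology sphere. Its reduced diagonal is stably a map $S^n\to S^{2n}$, hence null. So $c_R(L)\le2$ for all $R$.

Let $I\subset\mathbb F_2[\pi_1Y_0]$ be the augmentation ideal. Since $|\pi_1Y_0|$ is even, the connecting map $H^0(Y_0;\mathbb F_2)\to H^1(Y_0;I)$ is injective. The Künneth theorem then gives a nonzero product of $r$ degree-one classes on $Y_0^r$, hence on $L$. Thus $\tau_{H\mathbb F_2}(L)>r$.

(2) By the Berstein–Švarc theorem [DR], $\operatorname{cat}(L)=n+1$ implies that some degree-one class with local coefficients has nonzero $n$-th power. So $\tau_{H\mathbb Z}(L)=n+1$. Also $\operatorname{Crit}(L)\le n+1$ by [T].

(3) Here $w_2=w_1^2$, so (W) holds. If $n=3$ and $\pi_1L$ is not free, then $\operatorname{cat}(L)=4$ by [GG], and (2) applies. Otherwise $n\le2$, or, by Perelman's theorem, $L$ is $S^3$ or a connected sum of $S^2$-bundles over $S^1$. In these cases $\operatorname{Crit}(L)=c_{\mathbb F_2}(L)$ by [T]. ∎

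## 3. Realising changes of a local model

Write $\Gamma_{dg}$ for the graph of $dg$, and $\pi$ for the cotangent projection. Signs are chosen so that the Hamiltonian $g\circ\pi$ translates the fibres by $dg$. A homotopy $j_s$ of Lagrangian immersions is *exact, with generating functions $G_s$*, if $j_s^*(\iota_{\partial_sj_s}\omega)=dG_s$.

In this section, $g$ is a smooth function on a manifold $W$, and $K\subset g^{-1}(0)$ is a compact set containing the critical set $Z$ of $g$. Put
$$B=\{t\,dg_x: x\in K,\ 0\le t\le1\}\subset T^*W.$$
Fix a vector field $v$ on $W\setminus K$ with $vg=1$.

**Lemma 3.1.** *Let $O$ be an open neighbourhood of $B$. There are arbitrarily small compact neighbourhoods $S$ of $K$, and smooth functions $\hat g$, such that:*

- *$\hat g=0$ near $K$, and $\hat g-g$ is supported in $\operatorname{int}S$;*
- *$v\hat g\ge0$;*
- *for $x\in S$, the segment from $dg_x$ to $d\hat g_x$ lies in $O$.*

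*Proof.* Choose $S$ and $\eta>0$ so that $t\,dg_x\in O$ for $x\in S$ and $0\le t\le1+\eta$. Take a cutoff $\beta$, supported in $\operatorname{int}S$ and equal to $1$ near $K$. The compact set $g^{-1}(0)\cap\operatorname{supp}d\beta$ misses $K$. So we may redefine $\beta$ on a thin slab $\{|g|<\delta_0\}$ by extending its values on $g^{-1}(0)$ along the flow of $v$. Then $v\beta=0$ on this slab.

For $\delta<\delta_0$, choose $\theta$ supported in $(-\delta,\delta)$, with $\theta(t)=t$ near $0$, $|\theta|\le\delta$ and $-\eta\le\theta'\le1$. Put $\hat g=g-\beta\,\theta(g)$. Then $v\hat g=1-\beta\theta'\ge0$, and
$$(1-s)\,dg+s\,d\hat g=(1-s\beta\theta')\,dg-s\theta\,d\beta .$$
For $s\in[0,1]$ the first coefficient lies in $[0,1+\eta]$, and the last term is $O(\delta)$. Take $\delta$ small. ∎

Now identify a neighbourhood of $L$ in $X$ with a fibrewise convex neighbourhood $\mathcal N$ of the zero section of $T^*L$.

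**Proposition 3.2.** *Let $n\ge4$, and let $W\subset L$ be open, with $W\cap L'=Z$ and $dg(K)\subset\mathcal N$. Assume that $K\setminus Z$ is a submanifold of dimension at most two. Suppose there is an exact homotopy $j_s$ of Lagrangian immersions of a neighbourhood of $K$ into $X$ such that:*

- *$j_0$ is an embedding into $L'$ with $j_0^{-1}(L)=Z$, and $j_1=dg$;*
- *near $Z$, we have $j_s=dg$ and $G_s=0$ for all $s$.*

*Then $K$ has a neighbourhood $U$ with the following property. For every $g'$ such that $g'-g$ is compactly supported in $U$, some $L''$ Hamiltonian isotopic to $L'$ satisfies*
$$L\cap L''=\bigl((L\cap L')\setminus Z\bigr)\cup\operatorname{crit}(g'),$$
*and $L''$ agrees with $L'$ near $(L\cap L')\setminus Z$.*

*Proof.* **Step 1: general position.** We arrange that each $j_s|_K$ is injective and that $j_s(K\setminus Z)$ misses $L$. Both conditions already hold near $Z$ and for $s$ near $0$ and $1$. Double points stay uniformly away from the diagonal, because the $j_s$ are immersions.

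Away from $Z$, we may compose one small sheet of $j_s$ with Hamiltonian diffeomorphisms supported in a small ball and a short time interval. This preserves the hypotheses, and it moves a given point in any direction independently of the other sheets. Finitely many such perturbations and Sard's theorem give the two conditions, since $1+2+2<2n$ and $1+2+n<2n$.

**Step 2: an ambient isotopy.** The $j_s$ are now embeddings near $K$. Extend $G_s\circ j_s^{-1}$ to a function on $X$ that vanishes near $Z$ and has differential $\iota_{\partial_sj_s}\omega$ along the image of $j_s$ near $j_s(K)$. Cut it off close to $j_s(K)$, so that its support misses $L$. The resulting flow takes $L'$ to a Lagrangian $L_1$. This equals $L'$ near $L$, and it equals $\Gamma_{dg}$ near $dg(K)$.

**Step 3: clearing $B$.** The set $(L_1\cap B)\setminus dg(K)$ is compact. It lies in the manifold
$$\{t\,dg_x:x\in K\setminus Z,\ 0<t<1\},$$
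which has dimension at most three. Since $n+3<2n$, a small Hamiltonian perturbation supported away from $L\cup dg(K)$ removes it. Call the result $L_2$. Then $B$ has an open neighbourhood $O\subset\mathcal N\cap T^*W$ with $L_2\cap O=\Gamma_{dg}\cap O$.

**Step 4: the modification.** Take $S$ and $\hat g$ from Lemma 3.1. Let $U\subset S$ be an open neighbourhood of $K$ on which $\hat g=0$. Given $g'$, put
$$h=(1-\varepsilon)\hat g+\varepsilon g'.$$
On $U$ we have $h=\varepsilon g'$, and outside $U$ we have $vh\ge\varepsilon$. Thus $\operatorname{crit}(h)=\operatorname{crit}(g')$.

For small $\varepsilon$, the segments from $dg_x$ to $dh_x$, for $x\in S$, lie in $O$. Multiply $(h-g)\circ\pi$ by a cutoff that is compactly supported in $O$ and equals $1$ near these segments. The time-one map of this Hamiltonian takes $L_2$ to $L''=(L_2\setminus dg(S))\cup dh(S)$. ∎

## 4. Proof of Theorem B

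Fix $A\in\ker(\pi_2L\to\pi_2X)$ with $w_2(A)\neq0$.

By Smale's theory [Sm, Mi], $L$ has a Morse function $f$ whose integral Morse complex is a direct sum of copies of $\mathbb Z$ and of complexes $\mathbb Z\xrightarrow{d}\mathbb Z$. The latter lie in degrees $k+1,k$ with $2\le k\le n-3$. By the Whitney trick, we may assume that geometric and algebraic counts of trajectories agree. We may then rearrange the critical values so that the two points of each pair are consecutive.

Call a pair *odd* if $d$ is odd. Exactly $\dim H_*(L;\mathbb F_2)$ critical points lie outside the odd pairs. We will remove all odd pairs.

### 4.1. Collapsing a pair to a critical graph

In this subsection, $f$ is a proper Morse function on an $n$-manifold, with gradient-like field $v$. Suppose that $q$ and $p$ are the only critical points in $f^{-1}[t_0,t_1]$, with $t_0<f(q)<f(p)<t_1$. Let their indices be $k$ and $k+1$, put $l=n-k-1$, and assume $k,l\ge1$. Suppose they are joined by $d\geq1$ transverse trajectories, called *edges*. Let $Z$ be the union of the edges with $p$ and $q$.

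Take Morse charts
$$(x^q,y^q)\in\mathbb R^k\times\mathbb R^{l+1},\qquad (x^p,y^p)\in\mathbb R^{k+1}\times\mathbb R^l$$
in which $v=(-x,y)$. Extend them along the open edges by the flow. In a middle level, they give parametrised tubular neighbourhoods of the ascending sphere of $q$ and the descending sphere of $p$.

By changing $v$ just below or just above that level, we can move either tubular neighbourhood by any ambient isotopy [Mi, Lemma 4.7]. So, without moving the spheres as sets, we arrange that near each intersection point each sphere is a fibre of the other's tubular neighbourhood. If $k,l\ge2$, we can also prescribe the distinct directions $a_i\in S^l$ and $b_i\in S^k$ of the $i$-th edge at $q$ and $p$. Assume that these directions lie in the first coordinate two-planes. This is automatic when $k=l=1$.

Choose $\mu_a\colon S^1\to[0,\infty)$ vanishing exactly at the $a_i$, with positive second derivative there. Using polar coordinates $(r,\theta)$ for $(y_1,y_2)$, put
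$$\psi_a(y)=e^{-1/r}\mu_a(\theta)+y_3^2+\dots+y_{l+1}^2.$$
Define $\psi_b(x)$ in the same way from the $b_i$.

**Lemma 4.1.** *There is a function $f_0$, equal to $f$ outside $f^{-1}(t_0,t_1)$, with $df_0=0$ on $Z$ and $vf_0>0$ on $f^{-1}[t_0,t_1]\setminus Z$. It is Morse–Bott along the open edges. For some $c,C>0$ it is given, up to an additive constant, by*
$$c\bigl(\psi_a(y^q)-C|x^q|^2\bigr)\ \text{ near }q,\qquad c\bigl(C|y^p|^2-\psi_b(x^p)\bigr)\ \text{ near }p.\tag{2}$$

*Proof.* Near $Z$, choose $\kappa$ with values in $[0,1]$, equal to $0$ near $q$ and $1$ near $p$, with $v\kappa\ge0$. Put
$$\ell_+=(1-\kappa)\psi_a(y^q)+\kappa C|y^p|^2,\qquad \ell_-=(1-\kappa)C|x^q|^2+\kappa\psi_b(x^p).$$
Near the compact parts of the edges where $\kappa$ varies, both $\psi_a(y^q)$ and $|y^p|^2$ vanish exactly on the descending manifold of $p$, with positive transverse Hessian. So $\psi_a(y^q)\le C|y^p|^2$ there for large $C$. Similarly $\psi_b(x^p)\le C|x^q|^2$ there.

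It follows that $\pm v\ell_\pm\ge0$, strictly where $\ell_\pm>0$. Hence $\ell=\ell_+-\ell_-$ is critical on $Z$ and satisfies $v\ell>0$ off $Z$. The ascending and descending manifolds are transverse, so $\ell$ is Morse–Bott along the open edges.

To globalise, choose $t_0<t_0'<f(q)<f(p)<t_1'<t_1$ and put $\Sigma=f^{-1}[t_0',t_1']$. Let $\chi$ be a cutoff, supported in $\operatorname{int}\Sigma$ and in the domain of $\ell$, that equals $1$ on an open set $V\supset Z$.

The orbit of any $z\in\Sigma\setminus V$ leaves $\Sigma$ in at least one time direction. A thin flow box along this orbit, disjoint from $Z$ and contained in $f^{-1}(t_0,t_1)$, supports a function $F_z$ with $vF_z\ge0$ on $\Sigma$ and $vF_z(z)>0$. By compactness, a finite sum $F$ of such functions has $vF>0$ on $\Sigma\setminus V$. For small $c_1>0$, we then have $v(F+c_1\chi\ell)>0$ off $Z$ on a neighbourhood of $\Sigma$.

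Let $\rho$ be the identity outside $(t_0,t_1)$ and constant on $[t_0',t_1']$, with $\rho'>0$ off $[t_0',t_1']$. For small $c_2>0$, take $f_0=\rho\circ f+c_2(F+c_1\chi\ell)$. ∎

### 4.2. A model in which the graph cancels

Let $d$ be odd. Introduce a cancelling pair of indices $1,2$ into the height function on $S^2\times\mathbb R$. The middle level is a torus, in which the ascending and descending circles meet once. By finger moves, make them meet transversely in $d$ points. Their complement is a union of open discs: cutting along one circle gives an annulus, and some arc of the other circle joins its two boundary components.

Lemma 4.1 gives a function $g_0$, which we normalise to vanish on its critical graph $Z'$. Put $K=g_0^{-1}(0)$. The flow identifies $K\setminus Z'$ with the complement of the two circles. So **$K\setminus Z'$ is a finite disjoint union of open two-discs**.

Let $Q(\zeta)$ be a quadratic form on $\mathbb R^{n-3}$ with $k-1$ negative and $l-1$ positive squares. On $W=S^2\times\mathbb R\times\mathbb R^{n-3}$ put $g=g_0+Q$, and regard $K$ as $K\times\{0\}$.

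> $(*)$ In any neighbourhood of $K$, some compactly supported change of $g$ removes all its critical points.

Indeed, $g_0^{-1}[-\delta,\delta]$ is a product cobordism for every $\delta>0$. So there is a function $g_0'$ without critical points that equals $g_0$ outside this slab and satisfies $|g_0'-g_0|\le2\delta$. Fix a cutoff $\chi(\zeta)$ with small support, equal to $1$ near $0$, and put $g'=g+\chi\,(g_0'-g_0)$. For small $\delta$, the $\zeta$-derivative of $g'$ vanishes only at $\zeta=0$. There $dg_0'\ne0$. This proves $(*)$.

Take one model for each odd pair of $f$. Apply Lemma 4.1 to that pair in $L$, using the directions $a_i,b_i$ and the functions $\mu_a,\mu_b$ of its model. From now on, $f_0$ is the resulting function on $L$, $Z$ is the union of its critical graphs, and $(W,g,K,Z')$ is the disjoint union of the models.

Multiply each $g_0$ by a suitable positive constant. By (2), a linear change of the quadratic variables then identifies the germs of $dg$ and $df_0$ at corresponding vertices, and it matches the edges. Reflecting a quadratic variable if necessary, we make these identifications preserve fixed orientations of $W$ and $L$. They then extend along the edges to an embedding of a neighbourhood of $Z'$ into $L$ that takes $Z'$ to $Z$.

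### 4.3. Extending over the discs

Let $\sigma$ be any embedding of a neighbourhood of $Z'$ into $L$ with $\sigma(Z')=Z$. Choose a closed disc $D_i$ in each component of $K\setminus Z'$, and put $K_0=K\setminus\bigcup\operatorname{int}D_i$. Take the discs so large that $\sigma$ is defined near $K_0$ and $\sigma(K_0)\cap\operatorname{crit}(f_0)=Z$.

The next lemma is the only place where the class $A$ is used.

**Lemma 4.2.** *Let $\bar\sigma\colon K\to L$ be a continuous extension of $\sigma|_{K_0}$. There is an embedding of a neighbourhood of $K$ into $L$ that equals $\sigma$ near $K_0$ and misses $\operatorname{crit}(f_0)\setminus Z$, and whose restriction to $K$ is homotopic to $\bar\sigma$ rel $K_0$ as a map into $X$.*

*Proof.* Since $2+2<n$, we may take the discs $\bar\sigma(D_i)$ to be embedded and disjoint, and to agree with $\sigma$ on collars. We may also assume that their interiors miss $\sigma(K_0)$ and the critical points.

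A normal framing of $D_i$ gives, through $d\sigma$, a normal framing of $\bar\sigma(D_i)$ along its boundary. The obstruction to extending it lies in $\pi_1SO(n-2)=\mathbb Z/2$. Adding $A$ to the disc changes this obstruction by $w_2(A)\neq 0$, and it does not change the homotopy class in $X$. So we may assume that all the framings extend. The tubular neighbourhood theorem gives the embedding. ∎

Since $L$ is simply connected, continuous extensions $\bar\sigma$ exist. Apply the lemma to the embedding of §4.2, and shrink $W$. We may then regard $W$ as an open subset of $L$, with $Z'=Z=W\cap\operatorname{crit}(f_0)$.

### 4.4. Matching the Lagrangians

The differentials $df_0$ and $dg$ agree near the vertices, and both functions are Morse–Bott along the open edges. Along an edge, use coordinates $(t,u)\in\mathbb R\times\mathbb R^{n-1}$, with the edge given by $u=0$, and dual coordinates $(t^*,u^*)$. By a partial Legendre transform, each of the two graphs has the form
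$$t^*=\partial_tS,\qquad u=-\partial_{u^*}S,\qquad\text{where } S=S(t,u^*)=O(|u^*|^2).$$
The difference $S_g-S_{f_0}$ vanishes for $t$ near the ends of the edge. Its Hamiltonian flow preserves $(t,u^*)$, fixes $L$ pointwise, and takes $\Gamma_{df_0}$ to $\Gamma_{dg}$ at time one. Cutting off, we get a compactly supported Hamiltonian diffeomorphism $\Psi$ of $T^*L$ that fixes $L$ pointwise and satisfies $\Psi(\Gamma_{df_0})=\Gamma_{dg}$ near $Z$.

After rescaling the fibres, and $f_0$ and $g$ with them, all of this takes place in $\mathcal N$, and $dg(K)\subset\mathcal N$. Put $\iota=\Psi\circ df_0$ and $L'=\iota(L)$. Then $L\cap L'$ consists of $Z$ and $\dim H_*(L;\mathbb F_2)$ transverse points.

Apply Lemma 4.2 a second time, now to the germ $\sigma=\iota^{-1}\circ dg$ along $Z$. The map $\iota\colon L\to\mathcal N$ is homotopic to the zero section, so it is a homotopy equivalence. We can therefore choose $\bar\sigma$ with $\iota\bar\sigma\simeq dg|_K$ rel $K_0$. The lemma gives an embedding $j_0=\iota\sigma$ of a neighbourhood of $K$ into $L'$, with $j_0^{-1}(L)=Z$. It equals $j_1=dg$ near $K_0$. On each $D_i$, the maps $j_0$ and $j_1$ are homotopic in $X$ rel boundary.

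We now use the following case of the relative parametric Gromov–Lees h-principle [Gr, §3.4.2; EM].

> Let two Lagrangian immersions of a neighbourhood of $D^2\subset\mathbb R^n$ into $X^{2n}$ agree near $\partial D^2$. Suppose their differentials are homotopic through Lagrangian bundle monomorphisms, relative to a neighbourhood of $\partial D^2$. Then near $D^2$ they are homotopic through Lagrangian immersions, relative to a neighbourhood of $\partial D^2$.

The usual relative cohomological condition is automatic here, by Stokes' theorem.

The space of Lagrangian frames at a point of $X$ is homotopy equivalent to $U(n)$. So the obstruction to covering our homotopy on $D_i$ by such monomorphisms lies in $\pi_2U(n)=0$. We obtain a homotopy $j_s$ of Lagrangian immersions near $K$ that is constant near $K_0$. Each $D_i$ is contractible and has connected boundary, so the homotopy is exact with $G_s=0$ near $K_0$.

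Proposition 3.2 and $(*)$ now remove $Z$ from the intersection and leave the transverse points unchanged. This proves Theorem B. ∎

**Proof of Corollary B′.** Let $Y=(S^2\cup_3e^3)^r$. Let $L$ be the connected sum of $M(Y)$ with the nontrivial linear $S^{n-2}$-bundle over $S^2$. Then $L$ is simply connected. Since $Y$ is $\mathbb F_2$-acyclic, $\dim H_*(L;\mathbb F_2)=4$.

The product of the $r$ integral degree-three generators on $Y$ is nonzero modulo $3$. Since $Y$ is a homotopy retract of $L$, both cuplengths exceed $r$.

A section of the sphere bundle gives an embedded sphere $A\subset L$ with $w_2(A)\ne0$. A unit conormal field lifts it to an isotropic sphere in $S^*L$. The symplectic normal bundle of this lift is a complexification, so it is trivial over $S^2$. Attach a Weinstein $3$-handle [W] to $D^*L$ along the lift, and complete. In the resulting manifold, $L$ is exact and $A$ is null-homotopic. Theorem B applies. ∎

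## 5. Proof of Theorem C

### 5.1. The manifold

We use an example of Iwase [I]. Let $\eta\colon S^3\to S^2$ be the Hopf map. Let $\alpha_1\in\pi_6(S^3)$ and $\alpha_2\in\pi_{13}(S^6)$ be Toda's elements of order three. The element $\alpha_2$ is a suspension, and $\alpha_1\circ\alpha_2$ is stably trivial. Iwase constructs a smooth $S^2$-bundle over $S^{14}$,
$$N=S^2\cup_\alpha e^{14}\cup e^{16},\qquad \alpha=\eta\circ\alpha_1\circ\alpha_2,$$
and proves that $\operatorname{cat}(N)=4$. (This is $3$ in his normalisation.)

Put $L=N\times S^m$. Suppose a function on $L$ has $r<\infty$ critical points. Some slice $N\times\{o\}$ contains none of them. This slice lies in a sublevel set below the maximum, and that sublevel set contains at most $r-1$ critical points. By the Lusternik–Schnirelmann theorem, it is covered by $r-1$ open sets that are contractible in $L$. Projecting to $N$ gives $\operatorname{cat}(N)\le r-1$. Hence **$\operatorname{Crit}(L)\ge5$**.

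Also $c_{\mathbb F_2}(L)=4$. So it suffices to construct $L'$ with at most four intersection points.

We will need the following fact:
$$\text{the adjoint }S^{12}\to\Omega S^2\text{ of }\alpha\text{ is stably trivial.}\tag{3}$$
The adjoint factors as $S^{12}\to S^5\to\Omega S^3\to\Omega S^2$. The first map desuspends $\alpha_2$, and the second is adjoint to $\alpha_1$. The James splitting gives $\pi_5^s(\Omega S^3)=\pi_3^s\oplus\pi_1^s$, and $\pi_1^s$ has no $3$-torsion. So the second map is stably $\pm\alpha_1$ on the bottom cell. Its composite with $\alpha_2$ is stably zero, which proves (3).

### 5.2. Equalising two critical values after stabilisation

Perturb the pullback of the height function on $S^{14}$ to a Morse function $f$ on $N$ with critical points $z_-,q,p,z_+$. They have indices $0,2,14,16$ and increasing values. Normalise $f(q)=0$, and put $N^\circ=N\setminus\{z_\pm\}$.

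**Lemma 5.1.** *For all large $m$, there are a nondegenerate quadratic form $Q$ on $\mathbb R^m$ and a function $F_1$ on $N\times\mathbb R^m$ with the same critical points as $F_0=f+Q$, such that $F_1-F_0$ is compactly supported in $N^\circ\times\mathbb R^m$, vanishes near $(q,0)$, and equals $-f(p)$ near $(p,0)$.*

*Proof.* Fix $0<c<f(p)$, and put $N_-=\{f\le c\}$. This is homotopy equivalent to the fibre $S^2$. Let $D_q\subset N_-$ be the ascending disc of $q$, and let $D_p\subset\{f\ge c\}$ be the descending disc of $p$.

The sphere $\partial D_p$ is null-homotopic in $N$. By the exact sequence of the bundle, it represents a multiple $\alpha'$ of $\alpha$. Put $T=S^2\cup_{\alpha'}e^{14}$. By general position, there is a map
$$\varphi\colon(T,S^2)\to(N^\circ,N^\circ\cap N_-)$$
with $\varphi(*)\notin D_q$, whose top cell is homotopic to $D_p$ as a map of pairs.

**Step 1: a compression.** Inside $T\times D^k$, put
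$$E=T\times S^{k-1}\cup S^2\times D^k,\qquad E'=T\times S^{k-1}\cup *\times D^k.$$
Let $\gamma\colon S^{13+k}\to E$ be the attaching map of the top cell of $T\times D^k$. We claim that for large $k$, the map $\gamma$ is homotopic into $E'$.

Use a tilde for pullbacks of the path fibration of $T$. The space $\widetilde E'\simeq\Omega T*S^{k-1}$ is $k$-connected, and the pair $(\widetilde E,\widetilde E')$ is $(k+1)$-connected. For $k\geq 12$, homotopy excision gives
$$\pi_{13+k}(E,E')\cong\pi_{13+k}(\widetilde E,\widetilde E')\cong\pi_{13+k}(\widetilde E/\widetilde E')=\pi_{13+k}\bigl(\Sigma^k(\widetilde{S^2}/\Omega T)\bigr).$$
Lift the characteristic map of $e^{14}$ to the path space, and take its product with $D^k$. This shows that, up to sign, $\gamma$ corresponds to the $k$-fold suspension of the image of $\alpha'$ under
$$\pi_{13}(S^2)\cong\pi_{13}(\widetilde{S^2},\Omega T)\to\pi_{13}(\widetilde{S^2}/\Omega T).$$
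By naturality, this homomorphism factors through the corresponding one for the path fibration $PS^2\to S^2$:
$$\pi_{13}(S^2)\to\pi_{13}(PS^2/\Omega S^2)=\pi_{13}(\Sigma\Omega S^2).$$
The latter sends a class to the suspension of its adjoint. The claim now follows from (3).

**Step 2: separating the spheres.** Fix such a $k$, and let $m=k+k'$ with $k'\ge k+13$. Put $Q=-|x|^2+|y|^2$ on $\mathbb R^k\times\mathbb R^{k'}$. In the level set $V=F_0^{-1}(c)\cap(N^\circ\times\mathbb R^m)$, the descending and ascending spheres are
$$S_p=V\cap(D_p\times\mathbb R^k\times0),\qquad S_q=V\cap(D_q\times0\times\mathbb R^{k'}).$$
Let $Y=\{(z,x)\in N^\circ\times\mathbb R^k:f(z)-|x|^2\le c\}$, and give $D^k$ a large radius.

Within $Y$, the descending flow moves $S_p$ to $\partial(D_p\times D^k)$. This sphere is homotopic in $Y$ to $(\varphi\times\mathrm{id})\circ\gamma$. By Step 1, it can therefore be homotoped in $Y$ off $D_q\times0$. Compose the homotopy with the continuous map
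$$Y\to V,\qquad(z,x)\mapsto\Bigl(z,\;x,\;\sqrt{c-f(z)+|x|^2}\;e_1\Bigr).$$
This homotopes $S_p$ off $S_q$ in $V$. Since $\dim V\ge2\dim S_p+2$, general position gives a compactly supported ambient isotopy of $V$ that separates the two spheres.

**Step 3: lowering $p$.** Use this isotopy to change the gradient-like field on a compact subset of $N^\circ\times\mathbb R^m$. No trajectory now joins $(q,0)$ to $(p,0)$. So the descending disc of $(p,0)$ extends to a level slightly below $0$, as a compact disc in $N^\circ\times\mathbb R^m$. The rearrangement construction [Mi, proof of Theorem 4.1], carried out near this disc, lowers the critical value of $(p,0)$ to $0$. It changes $F_0$ by a constant near $(p,0)$ and creates no critical points. ∎

### 5.3. Eight intersection points on four action levels

Cut off $(F_1-F_0)\circ\pi$ to get a compactly supported Hamiltonian $H^1$ on $T^*N^\circ\times T^*\mathbb R^m$ whose flow moves $\Gamma_{dF_0}$ linearly to $\Gamma_{dF_1}$. Write $\zeta=(x,y)$, and rescale:
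$$H^\varepsilon(z,z^*,\zeta,\zeta^*)=\varepsilon^2H^1(z,\,z^*/\varepsilon^2,\,\zeta/\varepsilon,\,\zeta^*/\varepsilon).$$
The time-one map of $H^\varepsilon$ takes the graph of $d(\varepsilon^2f+Q)$ to the graph of $d\bigl(\varepsilon^2F_1(z,\zeta/\varepsilon)\bigr)$. As $\varepsilon\to0$, the support shrinks to the origin in the factor $T^*\mathbb R^m$.

For small $\varepsilon$, compose $f$ with an increasing diffeomorphism of $\mathbb R$ to get a function $f_\varepsilon$ with $f_\varepsilon(z_\pm)=\pm1$ that equals $\varepsilon^2f$ near the projection of this support to $N$. Let $h\colon S^m\to[0,1]$ have exactly two critical points $o_-$ and $o_+$, with charts in which $h=|\zeta|^2$ and $h=1-|\zeta|^2$ respectively. Put $u=f_\varepsilon+h$ on $L$.

In each of the two charts, a linear symplectic shear $(\zeta,\zeta^*)\mapsto(\zeta+\Lambda_\pm\zeta^*,\zeta^*)$ fixes the zero section and takes $\Gamma_{dQ}$ to $\Gamma_{dh}$. Use these shears to insert one copy of $H^\varepsilon$ near each of $o_\pm$. This defines a compactly supported Hamiltonian $H$ on $T^*L$, with flow $\phi_s$. It vanishes over the open set $\Omega=N\times h^{-1}(\frac13,\frac23)$.

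The Lagrangian $L'=\phi_1(\Gamma_{du})$ meets $L$ exactly in the eight critical points of $u$. Near these points $H$ is locally constant. The values of $u+H$ there are:

| value | points | Morse indices for $u$ |
|---|---|---|
| $-1$ | $(z_-,o_-)$ | $0$ |
| $0$ | $(q,o_-),\ (p,o_-),\ (z_-,o_+)$ | $2,\ 14,\ m$ |
| $1$ | $(z_+,o_-),\ (q,o_+),\ (p,o_+)$ | $16,\ m+2,\ m+14$ |
| $2$ | $(z_+,o_+)$ | $m+16$ |

### 5.4. Merging the triples

Let $Z$ consist of the six points in the middle rows. None of them is a local extremum of $u$. Choose two disjoint embedded arcs in $L$, one through each triple, with endpoints in $Z$. Require that:

- the arcs miss the other two critical points;
- near each point of $Z$, the arc follows a null line of a Morse chart;
- between consecutive points of $Z$, the arc passes through $\Omega$.

Let $K$ be the union of the arcs. Put $g=u-u(x)$ near each $x\in Z$. Extend $dg$ along $K\setminus Z$ as a nowhere zero conormal field. This gives a function $g$ on a neighbourhood $W$ of $K$, with $g|_K=0$ and critical set $Z$.

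Near $K$, concatenate the two homotopies
$$\phi_{1-s}\circ du\qquad\text{and}\qquad d\bigl((1-s)u+sg\bigr).$$
The result is an exact homotopy $j_s$ from an embedding into $L'$ to $dg$, and it is constant near $Z$. Its generating functions $G_s$ are locally constant near $Z$. For $x\in Z$, the numbers $c_x(s)=\int_0^sG_t(x)\,dt$ satisfy
$$c_x(1)=-(u+H)(x).$$
So $c_x(1)$ is the same for the three points on each arc.

Near each arc, choose a partition of unity $\{\rho_x\}$ indexed by its three points, with $\rho_x=1$ near $x$ and $d\rho_x$ supported in $\Omega$. Over $\Omega$, the maps $j_s$ are sections of $T^*L$. We may therefore subtract $\sum_xc_x(s)\,d\rho_x$ from them. This changes neither $j_0$ nor $j_1$. The new generating functions $G_s-\sum_xG_s(x)\rho_x$ vanish near $Z$.

Proposition 3.2 now applies and provides a neighbourhood $U$ of $K$. It remains to change $g$ inside $U$ so that it has at most two critical points. This is Takens' merging construction, of which we include a proof.

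Collapsing each arc to a point gives a diffeomorphism
$$\Phi\colon W\setminus K\to W\setminus\{x_1,x_2\}$$
that is the identity outside a compact subset of $U$ and extends continuously over $K$. Apply Lemma 3.1, with one fixed $v$, to a basis of neighbourhoods of $K$ contained in $U$. This gives functions $\hat g_1,\hat g_2,\dots$. Each $\hat g_i\circ\Phi^{-1}$ extends smoothly by zero over $x_1$ and $x_2$. Choose $\varepsilon_i>0$ with sum $1$, decreasing so fast that
$$g'=\sum_i\varepsilon_i\,\hat g_i\circ\Phi^{-1}$$
converges in $C^\infty$. Then $g'-g$ is compactly supported in $U$.

At every point of $W\setminus K$, we have $v\hat g_i\ge0$ for all $i$, and $v\hat g_i=1$ for large $i$. So $g'$ has no critical points outside $\{x_1,x_2\}$.

Proposition 3.2 gives a Hamiltonian image of the zero section that meets it in at most $2+2=4$ points. This proves Theorem C. ∎
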